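\documentclass[a4paper,12pt,oneside]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{Thm}{Theorem}
\newtheorem*{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\newtheorem{Pro}{Proposition}

\DeclareMathOperator*{\av}{av}
\newcommand{\Cal}{\mathcal}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\VN}{\mathit{VN}}
\newcommand{\SL}{\mathit{SL}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}
\title[Rapid decay and weak compactness]{Rapid decay and weak compactness --
the von Neumann algebras of uniform lattices in $\SL(3,\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{list}{}{\setlength{\leftmargin}{5mm}\setlength{\itemindent}{-5mm}}
\item $\Gamma$ a countably infinite discrete group, $\lambda$ its left regular
representation, $\VN(\Gamma)$ the von Neumann algebra generated by
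$\lambda(\Gamma)$.
\item $M(A(G))$, $M_0(A(G))$ the bounded and the completely bounded multipliers
of the Fourier algebra of a group $G$.
\item $\kappa(F)$, for a finite non-empty set $F\subseteq\Gamma$, the least
constant such that $\norm{\lambda(f)}\le\kappa(F)\norm f_2$ for all $f$
supported in $F$.
\item $(\Cal M,\tau)$ a von Neumann algebra with a faithful normal tracial
state; $L^2(\Cal M)$ its completion for $(x\mid y)=\tau(y^*x)$, with norm
$\norm{\ }_2$. For a projection $p\ne0$ we put $\tau_p=\tau/\tau(p)$ on
$p\Cal Mp$.
\item $\Cal U(\Cal A)$ the unitary group of a von Neumann subalgebra
$\Cal A\subseteq p\Cal Mp$ (always with unit $p$), and $\Cal N(\Cal A)$ the
group of all $u\in\Cal U(p\Cal Mp)$ with $u\Cal Au^*=\Cal A$. For von Neumann
algebras, amenable means injective.
\item $\overline{\Cal H}$, $\overline{\Cal M}$ complex conjugates. For
$S\in\Cal B(\Cal H)$ we write $S^{(2)}=S\otimes\overline S$, an operator on
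$\Cal H\otimes\overline{\Cal H}$.
\item $\av$ the arithmetic mean over a finite index set.
\end{list}

\medskip\noindent
The group $\Gamma$ has the {\it rapid decay property} (RD) if, for some length
function, the values of $\kappa$ on finite subsets of the ball of radius $n$
are bounded by a polynomial in $n$ (\cite{Ha1}, \cite{Jo}). We need only
{\it subexponential decay} (compare \cite{KPT}):
\[
\lim_{n\to\infty}\kappa(F^n)^{1/n}=1\qquad
\text{for every finite non-empty }F\subseteq\Gamma .
\]
All actions $\Gamma\curvearrowright X$ preserve a standard probability measure.
An action is {\it compact} if the finite dimensional invariant subspaces span a
dense subspace of $L^2(X)$. Profinite actions are examples. The group $\Gamma$
is {\it properly proximal} \cite{BIP} if the algebra of right invariant
elements of $(l^\infty(\Gamma)/c_0(\Gamma))^{**}$ has no left invariant state.
A {\it Cartan subalgebra} of $\Cal M$ is a maximal abelian subalgebra $\Cal A$
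such that $\Cal N(\Cal A)$ generates $\Cal M$.

Given $\Cal A\subseteq p\Cal Mp$, let $\Cal H$ be the closure of $\Cal A$ in
$L^2(\Cal M)$. We use the following operators on $\Cal H$:
\[
\ell_a\xi=a\xi,\qquad r_a\xi=\xi a^*,\qquad \sigma_u\xi=u\xi u^*
\qquad(a\in\Cal A,\ u\in\Cal N(\Cal A)).
\]
A positive functional $\varphi$ on $\Cal B(\Cal H)$ will be called
{\it invariant} if $\varphi(S^*YS)=\varphi(Y)$ for all $Y$, whenever $S=\ell_v$
with $v\in\Cal U(\Cal A)$ or $S=\sigma_u$ with $u\in\Cal N(\Cal A)$. The
subalgebra $\Cal A$ is {\it weakly compact} if there is an invariant state with
$\varphi(\ell_a)=\tau_p(a)$ for all $a\in\Cal A$. This notion is due to Ozawa
and Popa; see \cite{OP}\,Prop.\,3.2 for its equivalent forms.

\begin{Thm}
Assume that $\Gamma$ has subexponential decay. Let $\Cal M$ be $\VN(\Gamma)$,
or $L^\infty(X)\rtimes\Gamma$ for an ergodic compact action, or a matrix
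algebra over one of these.
\begin{enumerate}
\item Every amenable von Neumann subalgebra of a corner $p\Cal Mp$ is weakly
compact.
\item Let $\Lambda$ be an infinite ICC group and $N$ an amenable normal
subgroup. If there is a non-zero *-homomorphism $\VN(\Lambda)\to\Cal M$, then
$l^\infty(N)$ has a mean which is invariant under left translation by $N$ and
under conjugation by $\Lambda$. For $n\ge3$ there is no non-zero
*-homomorphism $\VN(\SL(n,\Z))\to\Cal M$.
\item If $\Gamma$ is also properly proximal, then $\VN(\Gamma)$ has no Cartan
subalgebra. Moreover, for every free ergodic compact action, $L^\infty(X)$ is
the only Cartan subalgebra of $L^\infty(X)\rtimes\Gamma$ up to unitary
conjugacy.
\end{enumerate}
\end{Thm}

Uniform lattices in $\SL(3,\R)$ have (RD) by Lafforgue \cite{La} and are
properly proximal by \cite{BIP}. Mapping class groups of closed orientable
surfaces of genus at least $3$ have (RD) by Behrstock and Minsky \cite{BM} and
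are properly proximal by Horbez, Huang and L\'ecureux \cite{HHL}.

\begin{Cor}
Let $\Gamma$ be a uniform lattice in $\SL(3,\R)$, or the mapping class group of
a closed orientable surface of genus at least $3$.
\begin{enumerate}
\item[(a)] $\VN(\Gamma)$ has no Cartan subalgebra.
\item[(b)] $\VN(\SL(3,\Z))$ embeds into no amplification of $\VN(\Gamma)$. In
particular,
\[
\VN(\Gamma)\not\cong\VN(\SL(3,\Z)).
\]
\item[(c)] Let $\Gamma\curvearrowright X$ be free, ergodic and profinite, and
let $\Lambda\curvearrowright Y$ be any free ergodic action of a countable
group. If $L^\infty(X)\rtimes\Gamma\cong L^\infty(Y)\rtimes\Lambda$, then the
two actions are virtually conjugate.
\end{enumerate}
\end{Cor}

Statements (a) and (b) also hold for uniform lattices in $\SL(3,\C)$ and in
$\SL(3)$ over a non-archimedean local field (see \cite{La}, \cite{RRS} for (RD)
and \cite{BIP}, \cite{HHL} for proper proximality). In (b) one may replace
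$\SL(3,\Z)$ by any group containing $\Z^2\rtimes\SL(2,\Z)$ or
$\F_q[t]^2\rtimes\SL(2,\F_q[t])$. We do not decide whether $\VN(\SL(3,\Z))$ has
a Cartan subalgebra, nor whether (3) extends to all free ergodic actions.
Uniform lattices in other simple Lie groups of higher rank are covered as soon
as they are known to have subexponential decay, which is a weak form of
Valette's conjecture.

\medskip
Losert \cite{Lo} showed that $M(A(G))=M_0(A(G))$, with equal norms, for
$G=\SL(2,\R)$. For discrete groups containing a non-abelian free group the two
algebras differ (Bo\.zejko \cite{Bo}). It is $M_0(A(G))$ that has been used to
study group factors. Cowling and Haagerup \cite{CH} separated the factors of
lattices in $\mathit{Sp}(n,1)$, for different $n$, by the weak amenability
constant. Ozawa and Popa \cite{OP} proved (1) for algebras with the complete
metric approximation property, and Ozawa \cite{Oz2} proved the analogues of (1)
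and (2) for weakly amenable groups. These results underlie the theorems on
Cartan subalgebras in \cite{OP}, \cite{CS} and \cite{PV}. The first examples
without Cartan subalgebras, the free group factors, had been found by
Voiculescu \cite{Vo} by another method.

In higher rank the completely bounded multipliers meet two obstacles. First,
lattices in $\SL(3,\R)$ are not weakly amenable (\cite{Ha3}, see also
\cite{LS}). Boutonnet, Ioana and Peterson \cite{BIP} could therefore exclude
only the {\it weakly compact} Cartan subalgebras of their factors. Secondly,
completely bounded multipliers can be induced and restricted, so the resulting
approximation constants agree for all lattices of the same group (\cite{Ha3};
\cite{LL}\,Cor.\,1.2 for the Schatten class versions). The approach to Connes'
rigidity problem described in \cite{Sa} accordingly aims at separating lattices
of {\it different} Lie groups. We use instead the constant $\kappa(F)$, which
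bounds the norm of $1_F$ in $M(A(\Gamma))$ and gives no such control in
$M_0(A(\Gamma))$. As far as we know, (a) is the first proof of absence of
Cartan subalgebras for a lattice in a simple Lie group of higher rank, and (b)
gives the first pair of lattices in one such group whose factors are shown not
to be stably isomorphic.

Neither hypothesis of the Theorem can simply be omitted. The group
$\Z^2\rtimes\SL(2,\Z)$ is properly proximal (\cite{Oz1}, \cite{BIP}), and
$\VN(\Z^2)$ is a Cartan subalgebra of its factor. If $\Gamma$ is a uniform
lattice in $G=\SL(3,\R)$ and $\Lambda=\SL(3,\Z)$, then
$L^\infty(G/\Lambda)\rtimes\Gamma$ is stably isomorphic to
$L^\infty(\Gamma\backslash G)\rtimes\Lambda\supseteq\VN(\Lambda)$. So (2) fails
for general actions.

\bigskip\noindent
We turn to the {\sc proof} of the Theorem. The difficulty is that the Fourier
coefficients of an element of $\Cal N(\Cal A)$ may decay arbitrarily slowly. A
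long word in such elements need not be close to anything supported in a ball of
comparable radius. We shall see that a {\it random} word of length $n$
nevertheless keeps a correlation of size $e^{-\varepsilon n}$ with such a ball,
where $\varepsilon$ is as small as we please. On the other hand, an amenable
subalgebra meets the balls in only subexponentially many directions. The two
facts together exclude a spectral gap for a certain random walk on $\Cal H$,
and this produces the invariant state.

\medskip\noindent
First we put the {\bf decay} hypothesis into the form in which it is used. For
a finite dimensional subspace $W\subseteq\Cal M$ let
\[
\kappa_2(W)=\max\{\norm z: z\in W\otimes\overline W,\ \norm z_2\le1\},
\]
where both norms are taken in $\Cal M\,\bar\otimes\,\overline{\Cal M}$.
Consider the following condition.
\begin{enumerate}
\item[(D)] There is a weakly dense unital *-subalgebra
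$\Cal D\subseteq\Cal M$ with this property: for every finite set
$\Cal S\subseteq\Cal D$ there are finite dimensional subspaces
$W_n\subseteq\Cal M$ such that $W_n$ contains all products of $n$ elements of
$\Cal S$ and $\limsup_n\kappa_2(W_n)^{1/n}\le1$.
\end{enumerate}

\begin{Lem}\label{decay}
The algebras $\Cal M$ of the Theorem satisfy {\rm (D)}.
\end{Lem}

\begin{proof}
We begin with the familiar estimate for a direct product. Let $z$ be a function
on $\Gamma\times\Gamma$ supported in $F\times F$, and put
$f(\gamma)=\norm{\lambda(z(\gamma,\cdot))}$. For
$\xi\in l^2(\Gamma\times\Gamma)$ and $h\in\Gamma$,
\[
\norm{(z*\xi)(h,\cdot)}_2\le
\sum_\gamma f(\gamma)\,\norm{\xi(\gamma^{-1}h,\cdot)}_2 .
\]
Hence
\begin{equation}\label{prod}
\norm{\lambda_{\Gamma\times\Gamma}(z)}\le\norm{\lambda(f)}
\le\kappa(F)\norm f_2\le\kappa(F)^2\norm z_2 .
\end{equation}

Write $\Cal M=M_m(\C)\otimes(L^\infty(X)\rtimes\Gamma)$, allowing $X$ to be a
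point. The canonical unitaries are again denoted by $\lambda(\gamma)$. If
$b_1,\dots,b_d$ is an orthonormal basis of an invariant subspace
$B\subseteq L^2(X)$, then $\sum_l\lvert b_l\rvert^2$ is invariant. By
ergodicity it equals $d$, so $\norm{b_l}_\infty\le\sqrt d$. For such a space
$B$ and a finite set $F\subseteq\Gamma$ put
\[
W(B,F)=\operatorname{span}
\{c\otimes b\,\lambda(\gamma): c\in M_m(\C),\ b\in B,\ \gamma\in F\}.
\]
The union $\Cal D$ of these spaces is a unital *-subalgebra. Since the action
is compact, $\Cal D$ is dense in $L^2(\Cal M)$, hence weakly dense in $\Cal M$.

Let $D=m^2d$. The space $M_m(\C)\otimes B$ has an orthonormal basis
$c_1,\dots,c_D$ with $\norm{c_s}\le\sqrt D$, and the elements
$c_s\lambda(\gamma)$, $\gamma\in F$, form an orthonormal basis of $W=W(B,F)$.
Thus $z\in W\otimes\overline W$ can be written as
$\sum_{s,s'}(c_s\otimes\overline{c_{s'}})\,z_{ss'}$, where
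$\sum\norm{z_{ss'}}_2^2=\norm z_2^2$ and each $z_{ss'}$ is a linear combination
of the unitaries $\lambda(\gamma)\otimes\overline{\lambda(\gamma')}$ with
$\gamma,\gamma'\in F$. These unitaries belong to a trace preserving copy of
$\VN(\Gamma\times\Gamma)$. By \eqref{prod},
\[
\norm z\le D\,\kappa(F)^2\sum_{s,s'}\norm{z_{ss'}}_2
\le D^2\kappa(F)^2\norm z_2 .
\]
So $\kappa_2(W(B,F))\le(m^2\dim B)^2\kappa(F)^2$.

A finite set $\Cal S\subseteq\Cal D$ lies in some $W(B,F)$. Let $B^n$ be the
span of the products of $n$ elements of $B$. This is an invariant subspace, and
$\dim B^n\le(n+1)^d$ because $L^\infty(X)$ is commutative. The spaces
$W_n=W(B^n,F^n)$ are as required.
\end{proof}

\noindent
Next we measure the {\bf growth} of a subalgebra $\Cal A\subseteq p\Cal Mp$.
Let $e$ be the orthogonal projection of $L^2(\Cal M)$ onto $\Cal H$. For a
finite dimensional subspace $W\subseteq\Cal M$, with orthogonal projection
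$P_W$ and orthonormal basis $(f_l)$, put
\[
K_W=\sum_l ef_l\otimes\overline{ef_l}\ \in\ \Cal H\otimes\overline{\Cal H}.
\]
Then
\begin{equation}\label{kernel}
\norm{P_W\xi}_2^2=(\xi\otimes\overline\xi\mid K_W)\quad(\xi\in\Cal H),
\qquad
\norm{K_W}^2=\sum_{l,l'}\lvert(ef_l\mid ef_{l'})\rvert^2 .
\end{equation}
If $\Cal A=\VN(N)$ for a subgroup $N\subseteq\Gamma$ and $W$ is spanned by
$\lambda(F)$, then $\norm{K_W}^2=\lvert N\cap F\rvert$. The next lemma is
therefore an operator algebra version of Jolissaint's observation \cite{Jo}
that amenable subgroups of groups with (RD) have polynomial growth.

\begin{Lem}\label{growth}
If $\Cal A$ is amenable, then $\norm{K_W}\le\kappa_2(W)$.
\end{Lem}

\begin{proof}
Composing $\tau_p$ with a conditional expectation from $\Cal B(\Cal H)$ onto
$\Cal A$ shows that $\tau_p$ is an amenable trace on $\Cal A$. Therefore
$a\otimes\overline b\mapsto\tau_p(b^*a)$ extends to a state on
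$\Cal A\otimes_{\min}\overline{\Cal A}$ (\cite{BO}\,Th.\,6.2.7). On $\Cal M$,
the map $e$ is $x\mapsto E(pxp)$, where $E$ is the trace preserving expectation
of $p\Cal Mp$ onto $\Cal A$. This map is completely positive and contractive.
Consequently, for all scalars $c_{ll'}$,
\[
\Bigl\lvert\sum_{l,l'}c_{ll'}(ef_l\mid ef_{l'})\Bigr\rvert
\le\Bigl\lVert\sum_{l,l'}c_{ll'}f_l\otimes\overline{f_{l'}}\Bigr\rVert
\le\kappa_2(W)\Bigl(\sum_{l,l'}\lvert c_{ll'}\rvert^2\Bigr)^{1/2}.
\]
Now use the second formula in \eqref{kernel}.
\end{proof}

\noindent
The main step concerns {\bf random words}. We run two words which use the same
letters from $\Cal N(\Cal A)$ and independent letters from $\Cal A$. The first
feature keeps their quotient inside $\Cal A$. The second provides positivity.

\begin{Pro}\label{walk}
Assume that $\Cal M$ satisfies {\rm (D)} and that $\Cal A\subseteq p\Cal Mp$ is
amenable. Let $(u_i)_{i\in I}$ be a finite family in $\Cal N(\Cal A)$ and
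$(y_j)_{j\in J}$ a finite family of contractions in $\Cal A$. Suppose that $I$
and $J$ carry fixed point free involutions with $u_{i^*}=u_i^*$ and
$y_{j^*}=y_j^*$. Put
\[
\Sigma=\av_i\,\sigma_{u_i}^{(2)},\qquad L=\av_j\,\ell_{y_j}^{(2)},\qquad
\beta=\av_j\,\tau_p(y_j^*y_j).
\]
Then $\norm{L\Sigma}\ge\beta^4$.
\end{Pro}

\begin{proof}
We may assume $\beta>0$. Fix $0<\varepsilon<\beta$. For
$\alpha=(i,i')\in I^2$ and $j\in J$ put $x_{\alpha j}=u_iy_ju_{i'}$. By
Kaplansky's density theorem we can choose contractions
$\tilde u_i,\tilde y_j\in\Cal D$ within $\varepsilon\tau(p)/3$ of $u_i,y_j$ in
$\norm{\ }_2$, in such a way that $\tilde u_{i^*}=\tilde u_i^*$ and
$\tilde y_{j^*}=\tilde y_j^*$. The contractions
$\tilde x_{\alpha j}=\tilde u_i\tilde y_j\tilde u_{i'}$ then satisfy
$\norm{\tilde x_{\alpha j}-x_{\alpha j}}_2\le\varepsilon\tau(p)$. The
involution $(i,i',j)\mapsto(i'^*,i^*,j^*)$ replaces both $x_{\alpha j}$ and
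$\tilde x_{\alpha j}$ by their adjoints. Let $(W_n)$ be given by (D) for the
self-adjoint set $\Cal S=\{\tilde x_{\alpha j}\}$.

Define an operator on $L^2(\Cal M)$ by
\[
T\xi=\av_{\alpha,j}\ x_{\alpha j}^*\,\xi\,\tilde x_{\alpha j}.
\]
Its adjoint is $\xi\mapsto\av\,x_{\alpha j}\,\xi\,\tilde x_{\alpha j}^*$, so
the involution shows that $T$ is self-adjoint. Since $x_{\alpha j}\in p\Cal Mp$
and $\tau(x_{\alpha j}^*x_{\alpha j})=\tau(y_j^*y_j)$, we have
\[
(Tp\mid p)=\av_{\alpha,j}\,\tau(x_{\alpha j}^*\tilde x_{\alpha j})
\ge(\beta-\varepsilon)\,\tau(p).
\]
Apply Jensen's inequality to the spectral measure of $T$ at the unit vector
$\tau(p)^{-1/2}p$, as in the usual lower bound for return probabilities of a
symmetric random walk. This gives
\begin{equation}\label{jensen}
\norm{T^np}_2^2=(T^{2n}p\mid p)\ge\tau(p)\,(\beta-\varepsilon)^{2n}
\qquad(n\ge1).
\end{equation}

For $\boldsymbol\alpha\in(I^2)^n$ and $\mathbf j\in J^n$ put
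\[
w=x_{\alpha_1j_1}\cdots x_{\alpha_nj_n},\qquad
\tilde w=\tilde x_{\alpha_1j_1}\cdots\tilde x_{\alpha_nj_n}.
\]
Let $w',\tilde w'$ be the words formed with the same $\boldsymbol\alpha$ and a
second sequence $\mathbf j'\in J^n$. We have
$T^np=\av_{\boldsymbol\alpha,\mathbf j}w^*\tilde w$. By convexity of
$\norm{\ }_2^2$ and the trace property,
\begin{align*}
\norm{T^np}_2^2
&\le\av_{\boldsymbol\alpha}\,
\bigl\lVert\av_{\mathbf j}w^*\tilde w\bigr\rVert_2^2
=\av_{\boldsymbol\alpha,\mathbf j,\mathbf j'}
\tau(\tilde w'^*w'w^*\tilde w)\\
&=\av_{\boldsymbol\alpha,\mathbf j,\mathbf j'}
(\tilde w\tilde w'^*\mid ww'^*).
\end{align*}
The element $\tilde w\tilde w'^*$ is a contraction in $W_{2n}$. Hence each term
in the last mean has modulus at most $\norm{P_{W_{2n}}(ww'^*)}_2$. By
\eqref{jensen} and the Cauchy--Schwarz inequality,
\begin{equation}\label{lower}
\av_{\boldsymbol\alpha,\mathbf j,\mathbf j'}\norm{P_{W_{2n}}(ww'^*)}_2^2
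\ \ge\ \tau(p)^2(\beta-\varepsilon)^{4n}.
\end{equation}

It remains to bound the same mean from above. For $\xi\in\Cal A$ and
$\alpha=(i,i')$,
\[
x_{\alpha j}\,\xi\,x_{\alpha j'}^*
=\sigma_{u_i}\,\ell_{y_j}\,r_{y_{j'}}\,\sigma_{u_{i'}}\,\xi\ \in\ \Cal A .
\]
Thus $ww'^*$ belongs to $\Cal A$ and is obtained by applying $n$ such operators
to $p$. Put $R=\av_j r_{y_j}^{(2)}$ and $\Pi=\Sigma LR\Sigma$. All indices are
averaged independently, so
\[
\av_{\boldsymbol\alpha,\mathbf j,\mathbf j'}\
ww'^*\otimes\overline{ww'^*}=\Pi^n(p\otimes\overline p).
\]
The operators $\Sigma,L,R$ are contractions and $L$ commutes with $R$. Hence
$\norm\Pi\le\norm{L\Sigma}$. By \eqref{kernel} and Lemma~\ref{growth}, the left
side of \eqref{lower} equals
\[
\bigl(\Pi^n(p\otimes\overline p)\mid K_{W_{2n}}\bigr)
\ \le\ \norm{L\Sigma}^n\,\tau(p)\,\kappa_2(W_{2n}).
\]
Take $n$-th roots and let $n\to\infty$. By (D) we obtain
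$\norm{L\Sigma}\ge(\beta-\varepsilon)^4$. The operator $L\Sigma$ does not
depend on $\varepsilon$, so the assertion follows.
\end{proof}

\noindent
We now extract {\bf invariant states}. If the $y_j$ are unitary,
Proposition~\ref{walk} already gives almost invariant vectors, but the limit
states might be singular on $\Cal A$. A small damping of the $y_j$ prevents
this.

\begin{Lem}\label{state}
Assume that $\Cal M$ satisfies {\rm (D)} and that $\Cal A\subseteq p\Cal Mp$ is
amenable. For every $a\in\Cal A$ with $0\le a\le p$ there is an invariant state
$\varphi$ such that $\varphi(\ell_a)\le16\,\tau_p(a)$.
\end{Lem}

\begin{proof}
Fix finite sets $U\subseteq\Cal N(\Cal A)$ and $V\subseteq\Cal U(\Cal A)$, both
containing $p$. Let $(u_i)$ list $u$ and $u^*$ for each $u\in U$, and let
$(v_j)$ list $v$ and $v^*$ for each $v\in V$. For $0<t<1/9$ put
$g=(p-ta)^{1/2}$ and $y_j=gv_jg$. In the notation of Proposition~\ref{walk},
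\[
\beta=\av_j\,\tau_p\bigl((p-ta)(p-t\,v_j^*av_j)\bigr)\ge1-2t\,\tau_p(a),
\]
and $L=QL_0Q$, where $Q=\ell_g^{(2)}$ and $L_0=\av_j\ell_{v_j}^{(2)}$. Hence
$\norm{L\Sigma}\ge1-8t\,\tau_p(a)$. Choose a unit vector $\eta_t$ such that
$\xi_t=\Sigma\eta_t$ satisfies $\norm{L\xi_t}\ge1-8t\,\tau_p(a)-t^2$. Then
\begin{equation}\label{chain}
1-8t\,\tau_p(a)-t^2\le\norm{L_0Q\xi_t}\le\norm{(\ell_g\otimes1)\xi_t}
\le\norm{\xi_t}\le1 .
\end{equation}
Since
$\norm{(\ell_g\otimes1)\xi_t}^2=\norm{\xi_t}^2
-t\,((\ell_a\otimes1)\xi_t\mid\xi_t)$, squaring gives
\begin{equation}\label{marg}
((\ell_a\otimes1)\xi_t\mid\xi_t)\le16\,\tau_p(a)+2t .
\end{equation}

Let $t\to0$. From \eqref{chain} and $\norm{Q-1}\le t$ we get
$\norm{\Sigma\eta_t}\to1$ and $\norm{L_0\xi_t}\to1$. For a finite family of
vectors $\zeta_k$ with mean $\zeta$ one has
$\av\norm{\zeta_k-\zeta}^2=\av\norm{\zeta_k}^2-\norm\zeta^2$. Both $\Sigma$ and
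$L_0$ are means of a fixed finite family of unitaries, one of which is the
identity. It follows that $\norm{\xi_t-\eta_t}\to0$ and that
\[
\norm{S^{(2)}\xi_t-\xi_t}\to0\qquad
\text{for }S=\sigma_u\ (u\in U)\text{ and for }S=\ell_v\ (v\in V).
\]
For unitary $S$ we have
$S^*YS\otimes1=(S^{(2)})^*(Y\otimes1)S^{(2)}$. So a w*-cluster point of the
functionals $Y\mapsto((Y\otimes1)\xi_t\mid\xi_t)$ is a state $\varphi_{U,V}$
which is invariant under these operators $S$. By \eqref{marg},
$\varphi_{U,V}(\ell_a)\le16\,\tau_p(a)$. Finally take a w*-cluster point as $U$
and $V$ increase.
\end{proof}

The passage to a state extending the trace is a separation and exhaustion
argument of the kind used in \cite{Ha2} and \cite{OP}.

\begin{Pro}\label{wc}
If $\Cal M$ satisfies {\rm (D)}, then every amenable von Neumann subalgebra
$\Cal A\subseteq p\Cal Mp$ is weakly compact.
\end{Pro}

\begin{proof}
The functionals $a\mapsto\varphi(\ell_a)$, with $\varphi$ an invariant state,
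form a non-empty w*-compact convex set $C$ of hermitian functionals on
$\Cal A$. We claim that $C$ meets the w*-closed convex set
$C'=\{16\,\tau_p-\omega:\omega\in\Cal A^*,\ \omega\ge0\}$. Otherwise there is a
self-adjoint $a\in\Cal A$ of norm one whose minimum over $C$ is strictly larger
than its supremum over $C'$. This supremum is finite only if $a\ge0$, and then
it equals $16\,\tau_p(a)$. That contradicts Lemma~\ref{state}.

So there is an invariant state $\varphi$ with $\varphi(\ell_a)\le16\,\tau_p(a)$
for all $a\ge0$. We can then write $\varphi(\ell_a)=\tau(ha)$ with a non-zero
positive $h\in\Cal A$. Since $\sigma_u^*\ell_a\sigma_u=\ell_{u^*au}$,
invariance shows that $h$ commutes with $\Cal N(\Cal A)$. In particular $h$ is
central in $\Cal A$. Choose $c>0$ such that the spectral projection
$q=1_{[c,\infty)}(h)$ is non-zero, and put $k=h^{-1/2}q$. The operator $\ell_k$
commutes with all $\ell_v$ and $\sigma_u$. Therefore
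$\psi_q(Y)=\varphi(\ell_kY\ell_k)$ is an invariant positive functional, and
\begin{equation}\label{good}
\psi_q(\ell_a)=\tau(qa)\qquad(a\in\Cal A).
\end{equation}

Call a non-zero projection $q\in\Cal A$ {\it good} if it commutes with
$\Cal N(\Cal A)$ and some invariant positive functional $\psi_q$ satisfies
\eqref{good}. We have just shown that every amenable subalgebra of a corner
contains a good projection. Take a maximal orthogonal family of good
projections in $\Cal A$, and let $p'$ be $p$ minus their sum.

Suppose that $p'\ne0$. Then $\Cal Ap'\subseteq p'\Cal Mp'$ is amenable and
$\Cal N(\Cal A)p'\subseteq\Cal N(\Cal Ap')$. The closure of $\Cal Ap'$ in
$\Cal H$ reduces the operators $\ell_v$ and $\sigma_u$, which act on it as
$\ell_{vp'}$ and $\sigma_{up'}$. Take a good projection of $\Cal Ap'$ and
compose its functional with the compression to this subspace. We see that the
projection is also good for $\Cal A$, contrary to maximality.

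Hence $p'=0$. Since $\norm{\psi_q}=\tau(q)$, the sum
$\tau(p)^{-1}\sum_q\psi_q$ over our family converges in norm. It is an
invariant state taking the value $\tau_p(a)$ at $\ell_a$.
\end{proof}

\noindent
It remains to draw the {\bf conclusions}.

\begin{proof}[Proof of the Theorem]
Part (1) follows from Lemma~\ref{decay} and Proposition~\ref{wc}.

(2) Let $\theta:\VN(\Lambda)\to\Cal M$ be a non-zero *-homomorphism and put
$p=\theta(1)$. The factor $\VN(\Lambda)$ has a unique tracial state, so
$\tau_p\circ\theta$ is the canonical trace. Hence $\theta$ is injective and
normal. The algebra $\Cal A=\theta(\VN(N))$ is amenable, and
$\theta(\lambda(\Lambda))\subseteq\Cal N(\Cal A)$. The orthonormal basis
$\tau(p)^{-1/2}\theta(\lambda(s))$, $s\in N$, identifies $\Cal H$ with
$l^2(N)$. Under this identification $\ell_{\theta(\lambda(s))}$ is left
translation by $s\in N$, and $\sigma_{\theta(\lambda(\gamma))}$ is the
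permutation given by conjugation with $\gamma\in\Lambda$. The restriction to
$l^\infty(N)\subseteq\Cal B(l^2(N))$ of an invariant state, which exists by
(1), is the required mean.

Now let $\Cal O$ be $\Z$ or $\F_q[t]$, and take
$\Lambda=\Cal O^2\rtimes\SL(2,\Cal O)$ and $N=\Cal O^2$. Non-zero vectors have
infinite orbits, and $(1-\gamma)\Cal O^2$ is infinite for
$1\ne\gamma\in\SL(2,\Cal O)$. So $\Lambda$ is ICC. A translation invariant mean
on $N$ gives mass zero to $\{0\}$. If it were also invariant under conjugation,
$\SL(2,\Cal O)$ would preserve a mean on $\Cal O^2\setminus\{0\}$, where all
stabilizers are abelian. This would make $\SL(2,\Cal O)$ amenable, which it is
not. Thus there is no non-zero *-homomorphism from $\VN(\Lambda)$ to $\Cal M$.
By restriction the same holds for every group containing $\Lambda$, in
particular for $\SL(n,\Cal O)$ with $n\ge3$.

(3) We use the main theorem of \cite{BIP}. It states that for a properly
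proximal group $\Gamma$ the algebra $\VN(\Gamma)$ has no weakly compact Cartan
subalgebra, and that for a free ergodic action every weakly compact Cartan
subalgebra of $L^\infty(X)\rtimes\Gamma$ is unitarily conjugate to
$L^\infty(X)$. Cartan subalgebras are abelian, hence amenable. By (1), all
Cartan subalgebras of the algebras in question are weakly compact.
\end{proof}

\begin{proof}[Proof of the Corollary]
As recalled above, $\Gamma$ has (RD) and is properly proximal. So (a) follows
from (3). Amplifications are corners of matrix algebras, so (b) follows from
(2).

In (c), the isomorphism carries $L^\infty(Y)$ to a Cartan subalgebra of
$L^\infty(X)\rtimes\Gamma$. By (3), after an inner automorphism, it carries
$L^\infty(Y)$ onto $L^\infty(X)$. The actions are therefore orbit equivalent.
A free ergodic action which is orbit equivalent to a free ergodic profinite
action of an ICC group with property (T) is virtually conjugate to it
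(Ioana \cite{Io}\,Th.\,A). This applies to lattices in $\SL(3,\R)$. For the
mapping class groups considered here, the same implication holds for all free
ergodic actions (Kida \cite{Ki}).
\end{proof}

\end{document}
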